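\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}{Remark}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\NN{\mathbb{N}}
\def\ZZ{\mathbb{Z}}
\def\DD{\mathbb{D}}
\def\PP{\mathbb{P}}
\def\CCI{\overline{\CC}}
\def\cA{\mathcal{A}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\CV}{CV}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}
\title{No wandering domains for fibered rational maps\\ and random orbits of rational semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Sullivan's no wandering domains theorem to all fibered rational maps of degree two or greater, over any invariant probability measure on the base. No form of hyperbolicity is assumed. In fact we prove more: in almost every fiber, each orbit in the Fatou set is asymptotically shadowed, as closely as we wish in the hyperbolic metric, by the orbit of the same point restarted at a later time. The proof combines a hyperbolic area inequality with the uniform perfectness of fiberwise Julia sets.

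For independent random compositions of the generators of a rational semigroup, we show that almost surely all limit functions are constant, unless the generators share a Julia set. If the kernel Julia set is finite and non-critical, then almost surely the Julia set has area zero and the orbit of every Fatou component captures critical points. Finally, an example with two generators shows that the recurrence in the main theorem cannot be improved to periodicity.
\end{abstract}

\section{Introduction}
Fibered rational maps, introduced by Jonsson \cite{J} after Sester's work on fibered polynomials \cite{Se}, give one framework for random iteration \cite{FS}, rational semigroups \cite{HM} and skew products in several variables. Sumi \cite{S1,S2} studied them under semi-hyperbolicity. He controlled the limit functions on fiberwise Fatou components and deduced porosity, Johnness, rigidity and measure zero theorems. He also proved, with no hyperbolicity assumption, that fiberwise Julia sets are uniformly perfect.

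For a single rational map, the Fatou set is understood without hyperbolicity because of Sullivan's theorem \cite{Sul}. That theorem fails for individual sequences of polynomials \cite{Co} and for polynomial skew products over a parabolic basin \cite{ABDPR}. There are positive results for special bases and special kinds of noise. Elliptic polynomial skew products were treated by Peters and Raissy \cite{PR}, under conditions on the critical orbits, and recently by Ye \cite{Y2}. Sumi \cite{S3,S4} treated independent random compositions whose kernel Julia set is empty, or is finite with non-zero Lyapunov exponents.

The purpose of this paper is to show that an invariant probability measure on the base is all that is needed. Over any such measure there is no wandering family of Fatou components ({\bf Theorem~\ref{nowander}}). The same holds for orbits inside the components ({\bf Theorem~\ref{recurrence}}), which excludes the fibered analogue of Baker domains with positive hyperbolic step. We also bound the hyperbolic area of wandering sets ({\bf Theorem~\ref{area}}) and obtain a measure zero theorem ({\bf Theorem~\ref{measzero}}). These results are stated in Section~\ref{resf} and proved in Section~\ref{prf}.

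Section~\ref{resr} concerns rational semigroups. We show that random compositions have non-constant limit functions only in a degenerate case ({\bf Theorem~\ref{limitfn}}). We treat finite kernel Julia sets with no condition on Lyapunov exponents ({\bf Theorem~\ref{finiteker}}). We then show that Theorem~\ref{nowander} is sharp ({\bf Theorem~\ref{sharp}}). The proofs are in Section~\ref{prr}.

The starting point of the proof is Ye's new proof of Sullivan's theorem \cite{Y1,Y2} (see also \cite{PRW}). He compares the hyperbolic areas of punctured spheres before and after the critical values are removed, and that idea is his. We apply it to the pullbacks of three points and average over the length of the pullback. This shows that a dissipative part of the non-contracting dynamics would have a fundamental domain of finite area. Since $\ZZ$ is amenable, long unions of iterates of that domain would have small boundary. This contradicts a linear isoperimetric inequality, which follows from Sumi's uniform perfectness theorem. Arguments that set amenability against isoperimetry are familiar from invariant percolation \cite{BLPS}. The limit of the hyperbolic derivatives, which we use throughout, is the quantity used in \cite{BEFRS} to classify wandering domains of entire functions.

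\subsection{Results on fibered rational maps}\label{resf}
Let $\mathrm{Rat}_+$ be the space of rational maps of degree two or greater, with the topology of uniform convergence on $\CCI$.

\begin{df}\label{setting}
Let $(X,m)$ be a standard Borel probability space and $g:X\to X$ a Borel automorphism preserving $m$. Let $x\mapsto f_x$ be a Borel map from $X$ to a compact set $\Lambda\subset\mathrm{Rat}_+$. We put $Y=X\times\CCI$ and call
$$f:Y\to Y,\qquad f(x,z)=(gx,f_x(z)),$$
a {\bf fibered rational map over $(X,g,m)$}. We write $f_x^n=f_{g^{n-1}x}\circ\cdots\circ f_x$. The {\bf Fatou set} $F_x$ is the set of normality of $\{f^n_x\}_n$, and $J_x=\CCI\setminus F_x$ is the {\bf Julia set}.
\end{df}

\begin{rem}
This covers every fibered rational map of degree two or greater on a $\CCI$-bundle in the sense of \cite{J,S2}, with any invariant probability measure on the base. Indeed, finitely many local parameterizations give a Borel trivialization in which the fiber maps lie in a compact set. A non-invertible base can be replaced by its natural extension. In particular, Theorems~\ref{nowander} and \ref{recurrence} hold as stated for non-invertible $g$.
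\end{rem}

\noindent{\bf Notation:} We write $\Leb$ and $\dist$ for the spherical area and distance, and $\CV(h)$ for the set of critical values of $h$. Hyperbolic metrics have curvature $-1$. On each component of $F_x$, let $\rho_x$ be the density of the hyperbolic metric with respect to the spherical metric, and let $d_x$ be the hyperbolic distance. We put $\rho_x=\infty$ on $J_x$, and $d_x=\infty$ for points in different components. In the rest of Section~\ref{resf}, $f$ is any fibered rational map over $(X,g,m)$.

\begin{df}
Let $n\geq0$. A component $U$ of $F_x$ and a component $U'$ of $F_{g^nx}$ {\bf merge} if $f^k_x(U)=f^{k-n}_{g^nx}(U')$ for some $k\geq n$.
\end{df}

\begin{thm}[{\bf No wandering domains}]\label{nowander}
Let $A\subset X$ be a Borel set and $x\mapsto z(x)\in F_x$ a Borel map on $A$. Let $U_x$ be the component of $F_x$ containing $z(x)$. Then, for almost every $x\in A$, there are infinitely many $n\in\NN$ such that $g^nx\in A$ and $U_x$ merges with $U_{g^nx}$.
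\end{thm}

When $X$ is a point, this is exactly Sullivan's theorem. We deduce it from the following stronger statement.

\begin{thm}[{\bf Recurrence}]\label{recurrence}
Let $A\subset X$ be a Borel set. Then almost every $x\in A$ has the following property. For each compact connected set $L\subset F_x$ and each $\epsilon>0$, there are infinitely many $n\in\NN$ such that $g^nx\in A$, $L\subset F_{g^nx}$ and
\begin{equation}\label{shadow}
\lim_{k\to\infty}\ \max_{z\in L}\ d_{g^kx}\bigl(f^k_x(z),\,f^{k-n}_{g^nx}(z)\bigr)<\epsilon .
\end{equation}
\end{thm}

The limit exists because the maximum is non-increasing in $k$. The next result also gives information on the Julia sets.

\begin{df}
A Borel set $W\subset Y$ is {\bf wandering} if the relation $f^n(y)=f^k(y')$, with $y,y'\in W$ and $n,k\geq0$, implies $n=k$ and $y=y'$. For a Borel set $E\subset Y$ with fibers $E_x$, we put
$$\cA(E)=\int_X\int_{E_x}\rho_x^2\,d\Leb\,dm(x).$$
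A component $U$ of $F_x$ is {\bf contracting} if the hyperbolic diameter of $f_x^n(L)$ tends to zero for every compact set $L\subset U$.
\end{df}

\begin{thm}[{\bf Area inequality}]\label{area}
Every wandering set $W$ satisfies
$$\cA(W)\leq 2\pi\int_X\sharp\CV(f_x)\,dm(x).$$
In particular, $\Leb(W_x\cap J_x)=0$ for almost every $x$.
\end{thm}

The measure zero theorem in \cite[Theorem 1.18]{S2} assumes that no orbit in the Julia set converges to the non-semi-hyperbolic set without landing on it. The following result deals with orbits of this kind.

\begin{thm}[{\bf Measure zero}]\label{measzero}
Let $E\subset Y$ be a Borel set whose fibers are non-empty closed sets of area zero. Suppose that there is $\eta>0$ such that $f_x$ is injective on the $\eta$-neighborhood of $E_x$ for almost every $x$. Then, for almost every $x$, almost every $z$ with $\dist(f_x^n(z),E_{g^nx})\to0$ lies in a contracting component of $F_x$.
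\end{thm}

\subsection{Results on rational semigroups}\label{resr}
\begin{df}
Let $\tau$ be a Borel probability measure on $\mathrm{Rat}_+$ with compact support $\Lambda$, and let $G$ be the semigroup generated by $\Lambda$. We denote its set of normality by $F(G)$ and put $J(G)=\CCI\setminus F(G)$. The {\bf kernel Julia set} \cite{S3} is
$$J_{\ker}(G)=\bigcap_{h\in G}h^{-1}(J(G)).$$
The fibered rational map associated with $\tau$ has base $\Lambda^{\ZZ}$, with the shift $\sigma$ and the measure $\PP=\tau^{\ZZ}$, and fiber maps $f_\omega=\omega_1$.
\end{df}

\begin{thm}[{\bf Limit functions}]\label{limitfn}
For every such $\tau$, at least one of the following holds.
\begin{enumerate}
\item For almost every $\omega$, every limit function of $(f^n_\omega)_n$ on every component of $F_\omega$ is constant.
\item All elements of $G$ have the same measure of maximal entropy, hence the same Julia set, and some element of $G$ has a Siegel disk or a Herman ring.
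\end{enumerate}
\end{thm}

\begin{thm}[{\bf Finite kernel}]\label{finiteker}
Suppose that $J_{\ker}(G)$ is finite and contains no critical point of any element of $\Lambda$. Then, for almost every $\omega$, the following hold.
\begin{enumerate}
\item $\Leb(J_\omega)=0$.
\item Every component $U$ of $F_\omega$ is contracting, and $f^n_\omega(U)$ contains a critical point of $\omega_{n+1}$ for infinitely many $n$.
\end{enumerate}
\end{thm}

\begin{ex}
Fix any $\theta\in\RR$. Let $\tau$ be the distribution of $h_a(z)=e^{2\pi i\theta}z+z^2+az^3$, where $a$ is uniform in a closed disk not containing $0$. Then $\infty\in F(G)$. The set $J_{\ker}(G)\subset J(G)$ is forward invariant, so it has empty interior by Montel's theorem. For $z\in\CC\setminus\{0\}$, the set of values $h_a(z)$ has interior. Hence $J_{\ker}(G)\subset\{0\}$, and Theorem~\ref{finiteker} applies. Here the Lyapunov exponent at $0$ is zero, and $0$ may be a parabolic, Siegel or Cremer point of the generators.
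\end{ex}

For a single map, the times $n$ in Theorem~\ref{nowander} contain an arithmetic progression, and there are finitely many components up to merging. Neither property survives for fibered maps.

\begin{thm}[{\bf Sharpness}]\label{sharp}
There exist $h_+,h_-\in\mathrm{Rat}_+$ and an ergodic shift-invariant probability measure $m$ on $\{h_+,h_-\}^{\ZZ}$ such that, for $m$-almost every $\omega$, the following hold.
\begin{enumerate}
\item The points $2^k$, $k\in\ZZ$, lie in components of $F_\omega$ no two of which merge.
\item The set of $n\in\NN$ for which the components of $F_\omega$ and $F_{\sigma^n\omega}$ containing $1$ merge has density zero.
\end{enumerate}
\end{thm}

\subsection{Remark}
\begin{rem}
\begin{enumerate}
\item The skew products of \cite{ABDPR} do not contradict Theorem~\ref{nowander}. Their wandering domains lie over a parabolic basin, which carries no invariant probability measure.
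\item Our results concern the components of the fiberwise Fatou sets. The wandering domains of \cite{HM} are components of the smaller set $F(G)$, and we make no claim about them.
\item We do not know whether statement 1 of Theorem~\ref{finiteker} holds whenever $F(G)\neq\emptyset$ and two generators have different Julia sets.
\end{enumerate}
\end{rem}

\section{Tools and Proofs}
\subsection{Fundamental properties of fibered rational maps}
We have $f_x^{-1}(F_{gx})=F_x$. Hence $f_x$ maps each component of $F_x$ properly onto a component of $F_{gx}$ and does not increase hyperbolic distances. On a component without critical points it is a covering, and so a local isometry.

The set $\{(x,z)\mid z\in F_x\}$ and the functions $\rho_x(z)$ and $d_x(z,z')$ are Borel, since $J_x$ is a semicontinuous function of the sequence $(f_{g^nx})_{n\geq0}$ (Proposition~\ref{potential}). Since $f$ is finite-to-one, it maps Borel sets to Borel sets. Images and preimages of $m\times\Leb$-null sets are null.

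\begin{lem}\label{inj}
There is $r>0$, depending only on $\Lambda$, such that the universal covering $\DD\to U$ of any component $U$ of any $F_x$ is injective on every hyperbolic ball of radius $r$.
\end{lem}
\begin{proof}
We apply \cite[Theorem 1.6]{S2} to the shift on $\Lambda^{\NN}$. It gives a constant $C$ such that every annulus separating some $J_x$ has modulus less than $C$. By the collar lemma, a very short essential loop in $U$ yields an essential annulus in $U$ of very large modulus. Such an annulus separates $\partial U\subset J_x$.
\end{proof}

We fix this $r$ and denote by $v$ the area of a hyperbolic ball of radius $r$ in $\DD$. For $y=(x,z)$ with $z\in F_x$, let $B(y)$ be the ball of radius $r$ about $y$ for the distance $d_x$.

\subsection{Fundamental properties of rational semigroups}
Each $h\in G$ maps $F(G)$ into itself and $J_{\ker}(G)$ into itself. We have $J_\omega\subset J(G)$ for all $\omega$, and $J(G)=\overline{\bigcup_{h\in G}J(h)}$ by \cite[Corollary 3.1]{HM}.

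The measure of maximal entropy $\mu_h$ of $h\in\mathrm{Rat}_+$ is the unique non-atomic probability measure with $h^*\mu_h=\deg(h)\mu_h$, and its support is $J(h)$. If $a,b\in\mathrm{Rat}_+$ commute, this uniqueness gives first $b^*\mu_a=\deg(b)\mu_a$ and then $\mu_a=\mu_b$.

\subsection{Potential theory and measure theory}
\begin{prop}[{\cite[\S3]{J}, \cite[Proposition 2.2]{S2}}]\label{potential}
For $\omega\in\Lambda^{\NN}$, put $f^n_\omega=\omega_n\circ\cdots\circ\omega_1$. The measures $(f_\omega^n)^*\Leb$, normalized to have mass one, converge weakly to a measure $\mu_\omega$ with support $J_\omega$. The map $\omega\mapsto\mu_\omega$ is continuous, and hence $\omega\mapsto J_\omega$ is lower semicontinuous.
\end{prop}

If $\omega$ has period $n$, then $\mu_\omega$ is the measure of maximal entropy of $f^n_\omega$.

\begin{lem}\label{puncture}
Let $P^n_x=(f^n_x)^{-1}\{0,1,\infty\}$, and let $\rho^n_x$ be the hyperbolic density of $\CCI\setminus P_x^n$. Then $\liminf_n\rho_x^n(z)\geq\rho_x(z)$ for every $z\notin\bigcup_nP^n_x$.
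\end{lem}
\begin{proof}
Suppose that a disk $D$ misses $P_x^n$ for infinitely many $n$. By Montel's theorem, the corresponding measures $(f^n_x)^*\Leb$ are locally bounded on $D$. The degrees tend to infinity, so $D\cap J_x=\emptyset$ by Proposition~\ref{potential}. Thus every point of $J_x$ is the limit of a sequence $p_n\in P_x^n$.

Let $\varphi_n:\DD\to\CCI\setminus P_x^n$ be a universal covering with $\varphi_n(0)=z$. These maps omit three sequences with distinct limits, so they form a normal family. By Hurwitz's theorem, each limit is either constant or omits $J_x$. The Schwarz lemma gives the assertion.
\end{proof}

\subsection{Distortion lemma and isoperimetric inequality}
For $y=(x,z)$ with $z\in F_x$, let $\lambda_n(y)$ be the norm of the derivative of $f^n_x$ at $z$ with respect to the hyperbolic metrics. It is non-increasing in $n$, and we put
$$\lambda(y)=\lim_{n\to\infty}\lambda_n(y)\in[0,1].$$
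By the chain rule, $\lambda(y)=\lambda_n(y)\lambda(f^n(y))$. Hence
\begin{equation}\label{toone}
\lambda(y)>0\quad\Longrightarrow\quad\lambda(f^n(y))\to1 .
\end{equation}

\begin{lem}\label{distortion}
\begin{enumerate}
\item On a contracting component, $\lambda\equiv0$. On any other component, the zeros of $\lambda$ are isolated.
\item If $U\subset F_x$ is contracting, then $f^n_x(U)$ is contracting for every $n$, and it contains a critical point of $f_{g^nx}$ for infinitely many $n$.
\item For each $\eta>0$ there is $\eta'>0$ with the following property. If $\lambda(y)>1-\eta'$, then $\lambda>1-\eta$ on $B(y)$, and every iterate of $f$ is injective on $B(y)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $y\in U$. We lift $f_x^n:U\to f_x^n(U)$ to a map $\Phi_n:\DD\to\DD$ with $\Phi_n(0)=0$, where $0$ lies over $y$. For any subsequential limit $\Phi$, the lift of $\lambda$ is
$$|\Phi'(\zeta)|\,(1-|\zeta|^2)/(1-|\Phi(\zeta)|^2).$$
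So there are two cases. Either $\Phi_n\to0$, and then $U$ is contracting and $\lambda\equiv0$. Or every limit is non-constant, and then $\lambda$ has isolated zeros.

If $\lambda(y)>1-\eta'$, then $|\Phi_n'(0)|>1-\eta'$ for all $n$. For small $\eta'$, each $\Phi_n$ is therefore close to a rotation on the hyperbolic ball of radius $2r$ about $0$. In particular it maps the ball of radius $r$ injectively into itself. Statement 3 now follows from Lemma~\ref{inj}.

By statement 3 and (\ref{toone}), a component on which $\lambda\not\equiv0$ is not contracting. This completes the proof of statement 1. The first half of statement 2 follows from the chain rule. If $f^n_x(U)$ contains no critical point for all $n\geq N$, then $\lambda=\lambda_N\not\equiv0$ on $U$. This proves the second half.
\end{proof}

\begin{lem}\label{iso}
There is $c>0$, depending only on $r$, with the following property. For every $x$ and every Borel function $u:F_x\to[0,1]$ that is integrable for the hyperbolic area $dz$,
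$$\iint_{d_x(z,z')<r}u(z)u(z')\,dz\,dz'\leq(v-c)\int u\,dz.$$
\end{lem}
\begin{proof}
It suffices to work on one component $U$. We use the following known fact \cite{FR,Sug}. If a hyperbolic plane domain has injectivity radius at least $r$, then there is $C_1=C_1(r)$ such that
$$\mathrm{area}(D)\leq C_1\,\mathrm{length}(\partial D)$$
for every smooth relatively compact subdomain $D$, in the hyperbolic metric. By the coarea formula and completeness, $\int\varphi\leq C_1\int|\nabla\varphi|$ for every smooth integrable $\varphi\geq0$ on $U$.

Let $k(z,z')\geq0$ be a smooth kernel that depends only on the hyperbolic distance, is supported at distances less than $r$, and has integral one in each variable. By Lemma~\ref{inj}, one such kernel serves for all $U$. Put $\varphi(z)=\int k(z,z')u(z')\,dz'$. Then $\int\varphi=\int u$. Since $\int\nabla_zk(z,z')\,dz'=0$, there is $C_2=C_2(r)$ with
$$|\nabla\varphi(z)|\leq C_2\int_{d_x(z,z')<r}|u(z')-u(z)|\,dz'.$$
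For $s,t\in[0,1]$ we have $|s-t|\leq s+t-2st$. Therefore
$$\int u\leq 2C_1C_2\Bigl(v\int u-\iint_{d_x(z,z')<r}u(z)u(z')\Bigr),$$
and we may take $c=1/(2C_1C_2)$.
\end{proof}

\subsection{Proofs of results on fibered rational maps}\label{prf}
\noindent{\bf Proof of Theorem~\ref{area}.}
Put $\kappa=\int\sharp\CV(f_x)\,dm$ and $Q^n_x=P^n_x\cup\CV(f_{g^{-1}x})$. Let $a_n$ and $b_n$ be the measures on $Y$ obtained by integrating against $m$ the hyperbolic areas of $\CCI\setminus P_x^n$ and $\CCI\setminus Q^n_x$, respectively.

By the Schwarz lemma, $\beta_n=b_n-a_n$ is a non-negative measure. A sphere with $l$ punctures has area $2\pi(l-2)$, so
\begin{equation}\label{gb}
a_0(Y)=2\pi,\qquad \beta_n(Y)\leq2\pi\kappa .
\end{equation}

The map $f_x:\CCI\setminus f_x^{-1}(Q^n_{gx})\to\CCI\setminus Q^n_{gx}$ is a covering, and $f_x^{-1}(Q_{gx}^n)\supset P^{n+1}_x$. Since $m$ is invariant, it follows that
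$$a_{n+1}(E)\leq b_n(f(E))=a_n(f(E))+\beta_n(f(E))$$
for every Borel set $E$ on which $f$ is injective.

The sets $W_k=f^k(W)$ are pairwise disjoint, and $f$ is injective on each of them. Applying the last inequality $n$ times, we obtain
$$a_n(W)\leq a_0(W_n)+\sum_{k=1}^n\beta_{n-k}(W_k).$$
We sum over $n=1,\ldots,N$. In the sum, each of the measures $a_0,\beta_0,\ldots,\beta_{N-1}$ is evaluated on pairwise disjoint sets. Hence, by (\ref{gb}),
$$\frac1N\sum_{n=1}^Na_n(W)\leq\frac{2\pi}N+2\pi\kappa .$$
Lemma~\ref{puncture} and Fatou's lemma give $\cA(W)\leq\liminf_na_n(W)\leq2\pi\kappa$.
\qed\medskip

The next proposition is the main step. It implies that wandering subsets of non-contracting components have area zero, and not merely finite area.

\begin{prop}[{\bf Key proposition}]\label{key}
Let $E\subset Y$ be a Borel set contained in the union of the non-contracting components. Then, for $m\times\Leb$-almost every $y\in E$, there are infinitely many $n\in\NN$ such that $f^k(y)=f^{k-n}(y_n)$ for some $y_n\in E$ and some $k\geq n$.
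\end{prop}
\begin{proof}
Let $Y^+$ be the set of points whose whole grand orbit lies in $\{\lambda>0\}$. It is completely invariant. By Lemma~\ref{distortion}.1, it differs from the union of the non-contracting components by a countable set in each fiber.

On $Y^+$ we consider the $\sigma$-finite measure $\nu=\lambda^2\cA$, with fiber measures $\nu_x=\lambda^2\rho_x^2\Leb$. It is equivalent to $m\times\Leb$ on $Y^+$. By the chain rule, $f_x$ pulls back the metric $\lambda\rho_{gx}$ to $\lambda\rho_x$. So an iterate of $f$ preserves $\nu$, and the fiber measures, on any set where it is injective.

Write $y\sim y'$ if $f^n(y)=f^n(y')$ for some $n\geq0$. Equivalent points lie in the same fiber.

\smallskip
{\bf Claim 1:} There is a Borel set $Z\subset Y^+$ that meets each class in $Y^+$ exactly once. If $\pr:Y^+\to Z$ is the projection, then $T=\pr\circ f$ is a bijection of $Z$ that preserves $\nu$ and the fiber measures.

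\smallskip
Let $(D_j)$ be a countable base of disks in $\CCI$. Let $Y_j$ be the set of $(x,z)\in Y^+$ such that $z\in D_j$ and all $f^n_x$ are injective on $D_j$. By (\ref{toone}) and Lemma~\ref{distortion}.3, these sets cover $Y^+$. Each class meets each $Y_j$ at most once. We define $Z$ by selecting from each class its point in the first $Y_j$ that it meets.

The map $T$ is injective by the definition of $\sim$, and surjective because $f(Y^+)=Y^+$. The set $Y^+$ has a countable Borel partition such that, on each piece, $\pr$ is an injective restriction of some $f^n$ followed by the inverse of another. Hence $T$ preserves the measures, and Claim 1 holds. For the same reason, preimages of null sets under $\pr$ are null.

\smallskip
For $y,y'\in Y^+$ in the same fiber, let $d^\infty(y,y')$ be the limit of the non-increasing sequence of hyperbolic distances between $f^n(y)$ and $f^n(y')$. It depends only on the classes of $y$ and $y'$, and it is invariant under $f$ and $T$. For Borel sets $S,S'\subset Z$, put
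$$\Gamma(S,S')=\int_X(\nu_x\times\nu_x)\{(y,y')\in S_x\times S'_x\mid d^\infty(y,y')<r\}\,dm(x).$$
Then $\Gamma$ is symmetric, and $\Gamma(TS,TS')=\Gamma(S,S')$.

\smallskip
{\bf Claim 2:} For each $y\in Z_x$, we have $\nu_x\{y'\in Z_x\mid d^\infty(y,y')<r\}=v$.

\smallskip
The set in question is the increasing union of the sets $Z_x\cap f^{-n}(B(f^n(y)))$. Each of these has measure at most $v$, since $f^n$ is injective on $Z$ and $\lambda\leq1$.

Conversely, let $\eta>0$. For large $n$, Lemma~\ref{distortion}.3 shows that $\pr$ is injective on $B_n=B(f^n(y))\cap Y^+$ and that $\nu_{g^nx}(B_n)\geq(1-\eta)^2v$. The set $T^{-n}(\pr B_n)$ has the same measure and is contained in the set in question. This proves Claim 2.

\smallskip
{\bf Claim 3:} If $S\subset Z$ and $\nu(S)<\infty$, then $\Gamma(S,S)\leq(v-c)\nu(S)$.

\smallskip
Let $\nu_x(S_x)<\infty$. We apply Lemma~\ref{iso} on $F_{g^nx}$ to the function $u=\lambda^2\mathbf 1_{f^n(S_x)}$, whose integral is $\nu_x(S_x)$. It shows that the pairs in $S_x\times S_x$ whose $n$-th iterates are at distance less than $r$ form a set of measure at most $(v-c)\nu_x(S_x)$. Claim 3 follows on letting $n\to\infty$ and integrating over $x$.

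\smallskip
{\bf Claim 4:} $T$ is conservative.

\smallskip
By the Hopf decomposition \cite[\S1.1]{Aa}, $Z$ is the disjoint union of the conservative part $Z_c$ and of the sets $T^nW$, $n\in\ZZ$, for some Borel set $W$. If $f^n(y)=f^k(y')$ with $y,y'\in W$, then $T^ny=T^ky'$. So $W$ is wandering for $f$, and Theorem~\ref{area} gives $\nu(W)\leq\cA(W)<\infty$.

For $y\in Z_x$, put $\psi(y)=\nu_x\{y'\in W_x\mid d^\infty(y,y')<r\}$. The sets $T^{-n}W$ are disjoint, so Claim 2 gives $\sum_{n\geq0}\psi(T^ny)\leq v$. By recurrence, $\psi=0$ almost everywhere on $Z_c$. Thus $\Gamma(W,Z_c)=0$, and Claim 2 yields
$$\sum_{n\in\ZZ}\Gamma(W,T^nW)=\Gamma(W,Z)=v\,\nu(W).$$
Let $S_N=\bigcup_{n=0}^{N-1}T^nW$. By Claim 3,
$$(v-c)\,\nu(W)\geq\frac{\Gamma(S_N,S_N)}N=\sum_{|n|<N}\Bigl(1-\frac{|n|}N\Bigr)\Gamma(W,T^nW).$$
The right-hand side tends to $v\,\nu(W)$. Since $\nu(W)$ is finite, it is zero. This proves Claim 4.

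\smallskip
By Claim 4, for almost every $y\in E$ there are infinitely many $n$ such that $T^n(\pr y)\in\pr(E\cap Y^+)$. For these $n$ we have $f^n(y)\sim y_n$ for some $y_n\in E$, as required.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{recurrence}.}
Consider the pairs $(L,V)$ in which $V$ is a connected finite union of disks $D_j$, and $L\subset V$ is a non-empty finite union of closed disks $\overline{D_j}$. There are countably many such pairs. Every compact connected subset of $F_x$ lies in such an $L$ with $V\subset F_x$. So it suffices to treat one pair $(L,V)$ and one $\epsilon$.

Put $A_V=\{x\in A\mid V\subset F_x\}$. We call $n$ a \emph{return} of $x\in A_V$ if $g^nx\in A_V$ and (\ref{shadow}) holds. Fix $N\in\NN$, and let $R$ be the set of $x\in A_V$ that have no return $n\geq N$. We must show that $m(R)=0$.

Let $U_x$ be the component of $F_x$ containing $V$. We write $R=R_1\cup R_2$, where $U_x$ is contracting for $x\in R_1$ and is not contracting for $x\in R_2$.

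\smallskip
{\bf Case 1: the set $R_1$.} Suppose that $x,g^nx\in R_1$ and that $U_x$ merges with $U_{g^nx}$. Then the limit in (\ref{shadow}) is zero, so $n<N$. Consequently, for each $(x,z)\in Y$ there are at most $N$ integers $k\geq0$ such that
$$g^{-k}x\in R_1\quad\text{and}\quad z\in f^k_{g^{-k}x}(U_{g^{-k}x}).$$
We apply this to the critical points $z$ of $f_x$. By the invariance of $m$,
\begin{multline*}
\int_{R_1}\sharp\{k\geq0\mid f^k_x(U_x)\text{ contains a critical point of }f_{g^kx}\}\,dm(x)\\
\leq N\int_X(2\deg f_x-2)\,dm(x)<\infty .
\end{multline*}
By Lemma~\ref{distortion}.2, the integrand on the left is infinite. Hence $m(R_1)=0$.

\smallskip
{\bf Case 2: the set $R_2$.} Let $\tilde V\to V$ be a universal covering, and let $\tilde L\subset\tilde V$ be a compact set that projects onto $L$. The holomorphic maps $\tilde V\to\DD$ that vanish somewhere on $\tilde L$ form a compact family. So there is $M$ such that, among any $M$ of these maps, two are at hyperbolic distance less than $\epsilon$ from each other at all points of $\tilde L$.

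Suppose that $m(R_2)>0$. We apply Proposition~\ref{key} to $E=R_2\times L$. It gives a point $(x,z)\in E$, integers $n_1<\cdots<n_M$ with gaps at least $N$, points $(g^{n_i}x,z_i)\in E$, and an integer $k$ such that
$$f^{k-n_i}_{g^{n_i}x}(z_i)=f^k_x(z)\qquad(i=1,\ldots,M).$$
All the maps $f^{k-n_i}_{g^{n_i}x}$ send $V$ into the component $f_x^k(U_x)$. Choose a universal covering of this component by $\DD$ that sends $0$ to $f^k_x(z)$. Then each of the $M$ maps has a lift $\tilde V\to\DD$ vanishing at a point of $\tilde L$.

Hence two of the maps, with indices $i<j$, are at hyperbolic distance less than $\epsilon$ on $L$. This inequality persists under further iteration. So $n_j-n_i\geq N$ is a return of $g^{n_i}x\in R_2$, which is a contradiction.
\qed\medskip

\noindent{\bf Proof of Theorem~\ref{nowander}.}
The set $A$ is the union of the Borel sets $A_j=\{x\in A\mid\overline{D_j}\subset U_x\}$. We apply Theorem~\ref{recurrence} to $A_j$ with $L=\overline{D_j}$. Since the limit in (\ref{shadow}) is finite, $U_x$ and $U_{g^nx}$ merge.
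\qed\medskip

\noindent{\bf Proof of Theorem~\ref{measzero}.}
After removing an invariant null set from $X$, we may assume that the injectivity holds for every $x$. For $y=(x,z)$, put $e(y)=\dist(z,E_x)$. For $0<\delta<\eta$, put
$$W_\delta=\{y\in Y\mid\delta\leq e(y)<\eta,\ \ e(f^n(y))<\delta\text{ for all }n\geq1\}.$$
Suppose that $f^n(y)=f^k(y')$, with $y,y'\in W_\delta$ and $n\geq k$. Since $f$ is injective on $\{e<\eta\}$, we obtain $f^{n-k}(y)=y'$. This forces $n=k$ and $y=y'$. Thus $W_\delta$ is wandering.

By Theorem~\ref{area} and Proposition~\ref{key}, almost every point of $W_\delta$ lies in a contracting component. The same then holds for its iterated preimages. Finally, an orbit with $e(f^n(y))\to0$ meets either the null set $E$ or some $W_{1/j}$.
\qed

\subsection{Proofs of results on rational semigroups}\label{prr}
\noindent{\bf Proof of Theorem~\ref{limitfn}.}
Suppose that statement 1 fails. Take a typical $\omega$ for which $f^{n_j}_\omega\to\varphi$ on a disk $D\subset F_\omega$ from the countable base, with $\varphi$ univalent. Let $D^*$ be a disk whose closure lies in $\varphi(D)$. Then $D^*\subset f^{n_j}_\omega(D)$ for large $j$.

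\smallskip
{\bf Claim 1:} $D^*\subset F(G)$.

\smallskip
The conditional probability of the event $\{D\subset F_\omega\}$, given $\omega_1,\ldots,\omega_n$, is $\PP\{\omega'\mid f^n_\omega(D)\subset F_{\omega'}\}$. By L\'evy's zero-one law it tends to $1$. Hence $D^*\subset F_{\omega'}$ for almost every $\omega'$. By lower semicontinuity (Proposition~\ref{potential}), this holds for every $\omega'$. Taking periodic sequences, we see that $D^*$ meets no $J(h)$ with $h\in G$. Claim 1 follows.

\smallskip
Let $V$ be the component of $F(G)$ containing $D^*$. For $h\in G$, let $V_h$ be the component containing $h(V)$. For $i<j$, put $\gamma_{i,j}=f^{n_j-n_i}_{\sigma^{n_i}\omega}$. As $i\to\infty$, these maps tend to the identity on $D^*$. So for large $i$ they map $V$ into itself, and they tend to the identity on $V$.

\smallskip
{\bf Claim 2:} For each $h\in G$, the map $h:V\to V_h$ is a conformal isomorphism.

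\smallskip
Write $h=h_l\circ\cdots\circ h_1$ with $h_i\in\Lambda$. Fix countable bases for the space of holomorphic maps $D\to\CCI$ and for each $\Lambda^l$. By the conditional Borel--Cantelli lemma, almost every $\omega$ has the following property. If $f^n_\omega|_D$ lies in a basic open set for infinitely many $n$, then for infinitely many of these $n$ the word $(\omega_{n+1},\ldots,\omega_{n+l})$ lies in any prescribed non-empty basic open set.

We may therefore choose $(n_j)$, with the same limit $\varphi$, so that
$$\gamma_{j,j+1}=u_j\circ h^{(j)},\qquad u_j,h^{(j)}\in G,\qquad h^{(j)}\to h.$$
For large $j$ we have $h^{(j)}(V)\subset V_h$ and $u_j(V_h)\subset V$. A subsequential limit $u:V_h\to V$ of $(u_j)$ satisfies $u\circ h=\mathrm{id}_V$. So $h:V\to V_h$ is injective, and by the Schwarz lemma it is a covering. This proves Claim 2.

\smallskip
For a fixed large $i$, the maps $\gamma_{i,j}$ converge in $\Aut(V)$ as $j\to\infty$. There are only countably many possibilities for $V$ and $n_i$. So we can fix one component $V$ satisfying Claim 2 such that, with positive probability, $(f^n_\omega|_V)_n$ has a subsequence converging in $\Aut(V)$.

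Then $V$ is a recurrent state of the induced Markov chain on the components of $F(G)$. The compositions between successive visits to $V$ are independent and identically distributed in $\Aut(V)$. Let $H$ be the closed subgroup generated by the support of their distribution. With positive probability, the resulting random walk on $H$ visits a compact set infinitely often, so it is recurrent. A locally compact group that carries a recurrent adapted random walk is amenable and unimodular \cite[Chapter I]{GKR}.

The group $H$ is not discrete, since otherwise the walk would hit the identity, whereas all elements of $G$ have degree at least two. So $V$ is conformally an annulus, a punctured disk or a disk. In the first two cases $H\subset\mathrm O(2)$. In the last case, the identity component of $H$ is neither $\mathrm{PSL}_2(\RR)$, which is not amenable, nor the affine group, which is not unimodular. So it is a one-parameter group. If it is elliptic or hyperbolic, it has index at most two in its normalizer. If it is parabolic, it equals $H$ by unimodularity. In every case $H$ has an abelian subgroup of index at most two.

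It follows that the second iterates of any two elements of $G$ whose restrictions to $V$ lie in $H$ commute. So all these elements have the same measure of maximal entropy $\mu$. For almost every $\omega$, the map $f^n_\omega$ is such an element for infinitely many $n$. Approximating $(\omega_1,\omega_2,\ldots)$ by the corresponding periodic sequences, we obtain $\mu_\omega=\mu$ from Proposition~\ref{potential}. By continuity this holds for every $\omega$, so $\mu_h=\mu$ for all $h\in G$.

Hence $F(G)=F(h)$ for all $h\in G$. If $V_h=V$, then $V$ is an invariant Fatou component of $h$ on which $h$ is injective. It is therefore a Siegel disk or a Herman ring.
\qed\medskip

\noindent{\bf Proof of Theorem~\ref{finiteker}.}
Put $K=J_{\ker}(G)$ and $z_n=f^n_\omega(z)$. Let $\Omega$ be the set of pairs $(\omega,z)$ such that $z$ does not lie in a contracting component of $F_\omega$. By Fubini's theorem and Lemma~\ref{distortion}.2, it suffices to show that $\Omega$ is $\PP\times\Leb$-null.

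\smallskip
{\bf Claim:} $\dist(z_n,K)\to0$ for almost every $(\omega,z)\in\Omega$.

\smallskip
We first show that $\dist(z_n,J(G))\to0$. This is clear if $z\in J_\omega$. Otherwise we may assume that $\lambda(\omega,z)>0$. Statement 2 of Theorem~\ref{limitfn} would give $K=J(G)$, which is infinite. So statement 1 holds, and the spherical derivative of $f_\omega^n$ at $z$ tends to zero. Since $\lambda(\omega,z)>0$, it follows that $\rho_{\sigma^n\omega}(z_n)\to\infty$. Hence $\dist(z_n,J_{\sigma^n\omega})\to0$, as required.

Now let $\eta>0$. Each point outside $K$ is mapped into $F(G)$ by some element of $G$. By compactness, there are $l\in\NN$, $p>0$ and a compact set $L\subset F(G)$ with the following property. The random orbit of any point at distance at least $\eta$ from $K$ meets $L$ within $l$ steps with probability at least $p$. By the conditional Borel--Cantelli lemma, almost every orbit that is $\eta$-far from $K$ infinitely often meets $L$ infinitely often. This proves the Claim. If $K=\emptyset$, the same argument shows that $\Omega$ is null.

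\smallskip
Suppose that $K\neq\emptyset$. The finite sets $f^n_{\sigma^{-n}\omega}(K)$ decrease to a non-empty set $E_\omega$, and $\omega_1(E_\omega)=E_{\sigma\omega}$. By ergodicity, $\sharp E_\omega$ is almost surely equal to a constant $e$. So $\omega_1$ is injective on $E_\omega$. Since $\Lambda$ is compact and its elements have no critical points in $K$, the map $\omega_1$ is injective on a neighborhood of $E_\omega$ of uniform size.

The number $\sharp f_\omega^n(K)$ is non-increasing in $n$ and has the same distribution as $\sharp f^n_{\sigma^{-n}\omega}(K)$. So it eventually equals $e$. Since $f^n_\omega(K)\supset E_{\sigma^n\omega}$, almost surely $f^n_\omega(K)=E_{\sigma^n\omega}$ for large $n$.

If $\dist(z_n,K)\to0$, then by the equicontinuity of $\Lambda$ the points of $K$ nearest to $z_n$ eventually form an orbit. Hence $\dist(z_n,E_{\sigma^n\omega})\to0$. Theorem~\ref{measzero} now shows that $\Omega$ is null.
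\qed\medskip

To prove Theorem~\ref{sharp}, we need a suitable base. Let $s=s_1s_2\cdots$ be the fixed point, starting with $+$, of the substitution
$$+\ \mapsto\ {+}{+}{-}{+}{+},\qquad -\ \mapsto\ {-}{-}{+}{-}{-}.$$
Let $X\subset\{\pm1\}^{\ZZ}$ be the set of sequences all of whose finite words occur in $s$. The substitution is primitive, so the shift on $X$ has a unique invariant probability measure $m$. For $\omega\in X$, put $S_n(\omega)=\omega_1+\cdots+\omega_n$.

\begin{lem}\label{walk}
Let $\omega\in X$ and $b\in\ZZ$.
\begin{enumerate}
\item In a time interval during which $S_n(\omega)\neq b$, each of the values $b\pm k$, $k\in\NN$, is taken fewer than $9^k$ times.
\item The set $\{n\mid S_n(\omega)=b\}$ has density zero.
\item For $m$-almost every $\omega$, this set is infinite.
\end{enumerate}
\end{lem}
\begin{proof}
The partial sums $S_t$ of $s$ satisfy $S_{5t}=3S_t$, and $3\nmid S_t$ when $5\nmid t$. So for $t\geq1$ the $3$-adic valuation of $S_t$ equals the $5$-adic valuation of $t$.

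Suppose that $S_t=a$ at nine times $t_1<\cdots<t_9$. These times have the same $5$-adic valuation $j$. Between two consecutive multiples of $5^{j+1}$ there are only four integers of valuation $j$. So the two multiples adjacent to $t_5$ lie in $[t_1,t_9]$. The value $a$ lies strictly between the values of $S$ at these two multiples. Thus a time interval that contains nine visits to $a$ also contains visits to $a-1$ and to $a+1$. This property passes to every $\omega\in X$.

If $N_k$ is the number of visits to $b+k$ in the interval of statement 1, then $N_0=0$ and $N_k\leq8(N_{k-1}+1)$. The same holds for $b-k$. This gives statement 1.

Each block of order $j$ of the substitution consists of five blocks of order $j-1$, and any given value lies in the range of at most four of them. So the set in statement 2 has upper density at most $(4/5)^j$ for every $j$.

Finally, $S_{5^j}=3^j=o(5^j)$, so $\int\omega_1\,dm=0$. By Atkinson's theorem \cite{At}, the sums of an integer-valued function of mean zero over an ergodic system almost surely vanish infinitely often. Statement 3 follows from this and the property of nine visits.
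\end{proof}

\noindent{\bf Proof of Theorem~\ref{sharp}.}
For $k\in\ZZ$, put $U_k=\{2^ke^u\mid|u|\leq\frac1{10}\}$. We say that a point $2^ke^u\in U_k$ has \emph{level} $k$ and \emph{error} $|u|$. Put
$$C=\{e^u\mid|u|=\tfrac15\},\qquad\Delta=\{z\mid|z+1|\leq\tfrac1{10}\}.$$
We claim that there are rational maps $h_\pm$ such that:
\begin{enumerate}
\item[(a)] if $k\neq0$ and $z\in U_k$, then $h_\pm(z)=2^{\pm1}ze^u$ with $|u|\leq16^{-|k|}/100$;
\item[(b)] if $z\in U_0$, then $h_\pm(z)$ has level $\pm1$ and error at most $1/100$;
\item[(c)] $|h_\pm+1|\leq1/20$ on $C\cup\Delta$.
\end{enumerate}
Let $q(z)=z^4/(z-i)^8$, so that $|q|=O(16^{-|k|})$ on $U_k$. We look for maps of the form $h_\pm(z)=2^{\pm1}z(1+q(z)R_\pm(z))$. The compact sets
$$\{|z|\leq\tfrac13\},\quad\{|z|\geq3\},\quad U_{-1},\quad U_1,\quad U_0,\quad C,\quad\Delta$$
are disjoint. The first four cover all $U_k$ with $k\neq0$, and $q$ has no zeros or poles on the last three. By Runge's theorem, we can take $R_\pm$ rational, close to $0$ on the first four sets, and such that $h_\pm$ is close to $2^{\pm1}$ on $U_0$ and close to $-1$ on $C\cup\Delta$. This gives (a)--(c). Both sides of $C$ contain points mapped outside $\Delta$, so $h_\pm$ have degree at least two.

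We use the base of Lemma~\ref{walk}, with $f_\omega=h_{\omega_1}$. By (a) and Lemma~\ref{walk}.1, during a time interval in which its level is non-zero, an orbit accumulates an error of at most
$$\frac1{100}\sum_{k\geq1}\Bigl(\frac9{16}\Bigr)^k<\frac2{100}.$$
Together with (b), this shows by induction that $f^n_\omega(z)\in U_{k+S_n(\omega)}$ for all $n$, whenever $z$ has level $k$ and error at most $1/100$. By Montel's theorem, $2^k\in F_\omega$.

By (c), orbits that start near $C$ stay in $\Delta$ from the first step on, and are uniformly contracted there. So all limit functions on a Fatou component meeting $C$ are constants in $\Delta$. In particular, such a component contains no point $f^n_\omega(2^k)$.

Now consider two orbits of points of the form $2^k$, started at the same or at different times, whose levels differ. The difference of the levels is constant in time. By Lemma~\ref{walk}.3, almost surely the first orbit has level $0$ at arbitrarily late times. At these times the two orbits are separated by $C$, so they lie in different components. Hence the corresponding components never merge.

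This proves statement 1. It also shows that the set in statement 2 is contained in $\{n\mid S_n(\omega)=0\}$, which has density zero by Lemma~\ref{walk}.2.
\qed

\end{document}
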